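\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\caA}{\mathcal A}\newcommand{\caB}{\mathcal B}
\newcommand{\caC}{\mathcal C}\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}\newcommand{\caQ}{\mathcal Q}
\newcommand{\caR}{\mathcal R}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}\newcommand{\MI}{\mathrm I}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Fid}{\operatorname{Fid}}\newcommand{\vN}{\mathbin{\bar\otimes}}

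\begin{document}

\title{Anyons of gapped ground states in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the superselection sectors of a periodic pure state of a two-dimensional quantum spin system form a unitary modular tensor category whenever the state satisfies a clustering condition in trace norm. Approximate Haag duality is part of the conclusion. We verify the condition for gapped ground states that obey an area law and a sublinear bound on mutual information across a collar. According to a recent preprint of OpenAI, these bounds hold for all thermodynamic limits of uniformly gapped unique ground states. For commuting projector Hamiltonians with local topological order, we prove that the category is the Drinfeld center of a unitary fusion category.
\end{abstract}

\maketitle

\section{Introduction}

The anyons of a gapped two-dimensional spin system are expected to form a unitary modular tensor category \cite{Kitaev}. There should be finitely many types, each should have an antiparticle, and each non-trivial type should be detectable by braiding. For commuting projector Hamiltonians one expects more: the category should be a Drinfeld center, which excludes chiral anyon theories.

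Sector theory assigns a braided $C^*$-tensor category to any pure state that satisfies approximate Haag duality \cite{Naaijkens,Ogata}. The general construction yields none of the properties above, and the duality is one of its hypotheses. Much more is known for special states. Bols, Kj\ae r and Moon \cite{BKM} constructed four sectors of the double semion state and identified their category with $\mathrm{Rep}\,\mathcal D^\phi(\Z_2)$. The full category has since been computed for quantum double models \cite{BHNV} and for all Levin--Wen models \cite{BK1,BK2}, with Haag duality supplied by \cite{OPR}. For states obeying the exact entanglement bootstrap axioms, Kato and Ogata \cite{KO} proved Haag duality, matched the sectors with the finitely many bootstrap charges, and constructed conjugates. Liu and van Luijk \cite{LvL} characterized Haag duality by the vanishing of a conditional mutual information. The results in this paper require neither a solvable model nor a Markov condition.

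In Section \ref{sec:modular} we consider pure states that cluster in trace norm. We show that their cone inclusions have finite index, that periodicity then forces approximate Haag duality, and that the sectors form a unitary modular tensor category (Theorem \ref{thm:modular}). The last step adapts the two-interval method of Kawahigashi, Longo and M\"uger \cite{KLM} to a setting without conformal or reflection symmetry. The two-cone index was introduced for spin systems in \cite{Naaijkens13}.

Section \ref{sec:gapped} applies this to gapped ground states that satisfy two entropy bounds (Theorem \ref{thm:gapped}). With the estimates of \cite{OAI}, it follows that \emph{every periodic thermodynamic limit of uniformly gapped unique ground states satisfies approximate Haag duality and has a unitary modular tensor category of anyons} (Corollary \ref{cor:limits}). This corollary is the only statement that depends on that preprint.

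In Section \ref{sec:commuting} we prove that \emph{the anyons of every periodic commuting projector model with local topological order form a Drinfeld center} (Theorem \ref{thm:center}). Together with \cite{BK2}, this determines which categories such models realize. The closest earlier results are a Drinfeld center theorem for the bimodules of abstract spin chains, under hypotheses on the chain \cite{HJJY}, and obstructions to particular chiral theories in the study of quantum cellular automata \cite{HFH,KLH}; see also \cite{Yang}. The appendices contain the lattice estimates used in Sections \ref{sec:gapped} and \ref{sec:commuting}.

Two questions remain open here. We do not derive the entropy bounds from a gap in the GNS representation alone. We also do not decide whether zero correlation length, without a commuting Hamiltonian, forces a Drinfeld center.

\section{Modular tensor category for clustering states}\label{sec:modular}

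\subsection{Setup}

\subsubsection{Algebra of observables and state}
Each site of $\Gamma=\Z^2$ carries a copy of $\C^d$, $d\ge2$. We write $\caA_X$ for the $C^*$-algebra of observables in $X\subset\Gamma$, and $\caA=\caA_\Gamma$. Subsets of $\R^2$ are identified with the sites they contain. Cones are open, have any apex, and have opening angle in $(0,2\pi)$. The cone $\Lambda_\varepsilon$ is obtained by widening $\Lambda$ by the angle $\varepsilon$ on both sides. A \emph{square} is an axis-parallel square of sites, and $X^{+w}$ is the $w$-neighbourhood of $X$ in the sup norm.

Fix a pure state $\omega$ with GNS triple $(\pi_1,\caH,\Omega)$, and identify $\caA$ with $\pi_1(\caA)$. Put
\[
\caR(X)=\caA_X'',\qquad \widehat\caR(X)=\caR(X^c)'.
\]
By purity, $\caR(X)\subset\widehat\caR(X)$ is an irreducible inclusion of factors. We call $\omega$ \emph{periodic} if it is invariant under a finite-index subgroup of $\Z^2$. For disjoint $X,Y$ let $\omega_X$ be the restriction to $\caA_X$, and set
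\[
D(X,Y)=\|\omega_{X\cup Y}-\omega_X\otimes\omega_Y\|.
\]
We often use the following consequence of Uhlmann's theorem: states at norm distance $\varepsilon$ have purifications at distance at most $\sqrt\varepsilon$, one of which may be prescribed up to an isometry on the purifying system.

\subsubsection{Superselection sectors}

\begin{definition}
A \emph{sector} is a representation of $\caA$ on a separable Hilbert space whose restriction to $\caA_{\Lambda^c}$ is unitarily equivalent to that of $\pi_1$, for every cone $\Lambda$. We write $\Delta$ for the category of sectors and intertwiners, and $\Delta_f$ for the subcategory of finite direct sums of irreducible sectors.
\end{definition}

The first assumption says that two regions decouple if they come close to each other near only a few points.

\begin{assumption}\label{ass:cluster}
For all $N\in\mathbb N$ and $\kappa,\varepsilon>0$ there is an $R$ with the following property. If $Z\subset\R^2$ is a non-empty set of at most $N$ points and
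\[
|x-y|\ge R+\kappa\dist(x,Z)\qquad\text{for all }x\in X,\ y\in Y,
\]
then $D(X,Y)\le\varepsilon$.
\end{assumption}

This does not depend on the norm chosen on $\R^2$. It holds, for instance, if $D(X,Y)\le C\sum_{x\in X,y\in Y}|x-y|^{-\alpha}$ for some $\alpha>4$, since that sum is $O(R^{4-\alpha})$.

The second assumption is equivalent to the approximate Haag duality of \cite{Ogata}, by \cite[Theorem 2.5]{AHD}.

\begin{assumption}\label{ass:duality}
For every cone $\Lambda$ and every small $\varepsilon>0$ we have $\widehat\caR(\Lambda)\subset\caR(\Lambda_\varepsilon)$.
\end{assumption}

\begin{theorem}\label{thm:modular}
Let $\omega$ be a pure state satisfying Assumption \ref{ass:cluster}.
\begin{enumerate}
\item If $\omega$ is periodic, then Assumption \ref{ass:duality} holds.
\item If Assumption \ref{ass:duality} holds, then every sector is a direct sum of irreducible sectors, and $\Delta_f$ is a unitary modular tensor category. Its global dimension $\sum_a d(a)^2$ equals the two-cone index $[\widehat\caN_P:\caN_P]$ of Section \ref{sec:canonical}.
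\end{enumerate}
\end{theorem}

Without periodicity, approximate Haag duality can fail, as it does in the presence of a non-abelian anyon \cite{WW}. Assumption \ref{ass:cluster} is in force for the rest of this section.

\subsection{Cone algebras}

\subsubsection{Infiniteness and the split property}

\begin{lemma}\label{lem:split}
The factor $\caR(\Lambda)$ is infinite for every cone $\Lambda$. If $\Lambda_1,\Lambda_2$ have a common apex and their closures meet only there, then multiplication extends to an isomorphism $\caR(\Lambda_1)\vN\caR(\Lambda_2)\simeq\caR(\Lambda_1\cup\Lambda_2)$.
\end{lemma}

\begin{proof}
Suppose $\caR(\Lambda)$ is finite. Then $\omega_\Lambda$ is quasi-equivalent to the trace. By \cite[Corollary 2.6.11]{BR}, $\omega$ is then arbitrarily close to the trace on squares $Q=\{x\}^{+R}$ far inside $\Lambda$. Let $u$ be a traceless unitary at $x$. Then $\omega(u)\approx0$, and the vectors $u\Omega$ and $\Omega$ have almost the same restriction to $Q$. Uhlmann's theorem gives a unitary $u'\in\caR(Q^c)$ with $|\langle\Omega,u'u\Omega\rangle|\approx1$. For large $R$ this contradicts Assumption \ref{ass:cluster} with $Z=\{x\}$.

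For the second claim, remove a large disk from both cones and apply Assumption \ref{ass:cluster} with $Z$ the apex. The remaining sets $X,Y$ have $D(X,Y)<2$. So the factor states $\omega_{X\cup Y}$ and $\omega_X\otimes\omega_Y$ are not disjoint, and hence are quasi-equivalent. Restoring the disk tensors both sides with the same matrix algebra.
\end{proof}

\subsubsection{Finite index}

\begin{proposition}\label{prop:index}
Let $\Lambda$ be a cone, or a union of two cones as in Lemma \ref{lem:split}. There is a unique normal conditional expectation $E:\widehat\caR(\Lambda)\to\caR(\Lambda)$. It has finite index: $E(x)\ge\lambda x$ for some $\lambda>0$ and all $x\ge0$.
\end{proposition}

\begin{proof}
We compress operators to a large disk, using a collar that is thin where it crosses $\partial\Lambda$. Place the origin at the apex. Let $R$ be given by Assumption \ref{ass:cluster} for $N=4$, $\kappa=1/10$ and $\varepsilon=1/144$.

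\emph{Geometry.} For large $n$, let $Z$ be the set of points where the circle of radius $n$ meets the boundary rays, and put $t(x)=\dist(x,Z)$. Define
\[
X=\{|x|\le n-R-t(x)/10\},\qquad Y=\{|x|\ge n+R+t(x)/10\},\qquad B=\Gamma\setminus(X\cup Y).
\]
Then $X\supset\{|x|\le n/2\}$, $B\subset\{|x|\le2n\}$, and $D(X,Y)\le\varepsilon$. Split $B\setminus\Lambda$ into the part $V$ where $t<10R$ and the remainder $B_1$. The size of $V$ is bounded independently of $n$, so we can fix $\lambda_0>0$ with $\lambda_0\le d^{-2|V|}$ for all $n$.

A point $z$ of the circle has distance at least $t(z)/2$ from the rays. Hence a site $x\in B_1$ has distance at least
\[
t(x)/2-\tfrac32\bigl(R+t(x)/10\bigr)\ge R+t(x)/10
\]
from $\Lambda$. Its distance from the disk of radius $n/10$ is at least $2n/5$, which also exceeds $R+t(x)/10$. Therefore
\begin{equation}\label{eq:arcs}
D\bigl(B_1,\ \Lambda\cup\{|y|\le n/10\}\bigr)\le\varepsilon .
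\end{equation}

\emph{Compression.} Since $D(X,Y)\le\varepsilon$, there are an isometry $w:\caH_B\to\caK_1\otimes\caK_2$ and unit vectors $\xi_1\in\caH_X\otimes\caK_1$, $\xi_2\in\caK_2\otimes\caH_Y$ with $\|w\Omega-\xi_1\otimes\xi_2\|\le\sqrt\varepsilon$. Let $\varphi_2$ be the vector state of $\xi_2$, and define
\[
\Psi(x)=w^*\bigl((\id\otimes\varphi_2)(wxw^*)\otimes1\bigr)w\in\caA_{X\cup B},\qquad x\in B(\caH).
\]
This is a completely positive contraction and an $\caA_X$-bimodule map. Replacing $w\Omega$ by $\xi_1\otimes\xi_2$ and back gives $\|\omega\circ\Psi-\omega\|\le4\sqrt\varepsilon$ on $B(\caH)$.

If $x\in\widehat\caR(\Lambda)$, then $\Psi(x)$ commutes with $\caA_{X\setminus\Lambda}$. It is thus supported in $A\cup V\cup B_1$, where $A=(X\cup B)\cap\Lambda$. With $\mathrm{tr}_V$ the normalized trace, set
\[
\Phi_n(x)=(\id_A\otimes\mathrm{tr}_V\otimes\omega_{B_1})(\Psi(x))\in\caA_\Lambda .
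\]

Let $\chi$ be the vector state of $a\Omega$, where $a$ is a unitary supported in $\{|y|\le n/10\}$. Bimodularity gives $\|\chi\circ\Psi-\chi\|\le4\sqrt\varepsilon$, and \eqref{eq:arcs} gives $\|\chi_{A\cup B_1}-\chi_A\otimes\omega_{B_1}\|\le\varepsilon$. By Uhlmann's theorem, $\chi_A\otimes\omega_{B_1}$ has an extension $\chi'$ to $A\cup V\cup B_1$ within distance $2\sqrt\varepsilon$ of $\chi$. Every such extension satisfies $\lambda_0\chi'\le\chi_A\otimes\mathrm{tr}_V\otimes\omega_{B_1}$. So for $0\le x\le1$ in $\widehat\caR(\Lambda)$,
\[
\chi(\Phi_n(x))\ge\lambda_0\,\chi'(\Psi(x))\ge\lambda_0\bigl(\chi(x)-6\sqrt\varepsilon\bigr)=\lambda_0\bigl(\chi(x)-\tfrac12\bigr).
\]

\emph{Limit.} Let $\Phi:\widehat\caR(\Lambda)\to\caR(\Lambda)$ be a pointwise weak limit point of the $\Phi_n$. It is a completely positive contraction and an $\caA_\Lambda$-bimodule map. The vectors $a\Omega$, with $a$ a local unitary, are dense in the unit sphere. Hence
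\begin{equation}\label{eq:almostPP}
\Phi(x)\ge\lambda_0(x-\tfrac12)\qquad(0\le x\le1).
\end{equation}
Write $\Phi=\Phi^{\rm n}+\Phi^{\rm s}$ for the decomposition into normal and singular parts. For each normal state $\chi$ there are projections $q_i\uparrow1$ annihilated by the singular functional $\chi\circ\Phi^{\rm s}$. Applying \eqref{eq:almostPP} to $q_ixq_i$ and passing to the limit shows that $\Phi^{\rm n}$ satisfies \eqref{eq:almostPP} too.

By uniqueness of the decomposition and normality, $\Phi^{\rm n}$ is an $\caR(\Lambda)$-bimodule map. So $\Phi^{\rm n}(1)$ is a scalar in $[\lambda_0/2,1]$, and $E=\Phi^{\rm n}/\Phi^{\rm n}(1)$ is a normal conditional expectation. With $\lambda=\lambda_0/2$ it satisfies $\|E(y)\|\ge\lambda\|y\|$ for $y\ge0$. Taking $y=(E(x)+\delta)^{-1/2}x(E(x)+\delta)^{-1/2}$ and $\delta\downarrow0$ gives $E(x)\ge\lambda x$. Uniqueness holds because the inclusion is irreducible.
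\end{proof}

\subsubsection{Haag duality from periodicity}

\begin{proof}[Proof of Theorem \ref{thm:modular}(1)]
By taking commutants, it suffices to treat cones $\Lambda$ of angle less than $\pi$. Choose a period $e$ of $\omega$ pointing into $\Lambda$. Let $U$ be the unitary that implements translation by $e$ and fixes $\Omega$. The cones $\Lambda^k=\Lambda-ke$ increase to the plane. Let $E_k$ be their conditional expectations, which are translates of $E_0$.

Take $x\in\widehat\caR(\Lambda)$. By bimodularity, $E_k(x)\in\caR(\Lambda^k)$ commutes with $\caA_{\Lambda^c}$. Since $\Lambda^k\setminus\Lambda_\varepsilon$ is a finite subset of $\Lambda^c$, it follows that $E_k(x)\in\caR(\Lambda_\varepsilon)$. We show that $E_k(x)\to x$ weakly.

Let $a,b$ be local and put $y=a^*xb$. Then $y\in\widehat\caR(\Lambda^j)$ for some $j$, and for large $k$,
\[
\langle a\Omega,E_k(x)b\Omega\rangle=\omega(E_k(y))=(\omega\circ E_0)(U^kyU^{-k}).
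\]
The operator $U^kyU^{-k}\in\widehat\caR(\Lambda+(k-j)e)$ eventually commutes with any given local operator. Its weak limit points are therefore scalars, and they equal $\omega(y)$. As $\omega\circ E_0$ is normal, the right-hand side tends to $\omega(y)=\langle a\Omega,xb\Omega\rangle$.
\end{proof}

\subsection{Braided tensor category}

From now on Assumption \ref{ass:duality} holds as well. Fix an apex $o\notin\Gamma$. For an arc $I$ of directions, let $\Lambda_I$ be the corresponding cone at $o$, and write $\caA_I=\caA_{\Lambda_I}$ and $\caM(I)=\caR(\Lambda_I)$. The complementary arc is $I'$. The next lemma is a variant of \cite[Theorem 2.5]{AHD}, with essentially the same proof.

\begin{lemma}\label{lem:generic}
There is a countable dense set of directions, whose rays contain no sites, such that $\caM(I)'=\caM(I')$ for all arcs with endpoints in this set.
\end{lemma}

\begin{proof}
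For $\xi,\eta$ in a countable dense subset of $\caH\otimes\ell^2$, consider the distance from $\eta$ to $\{(x\otimes1)\xi:x\in\caM(I),\ \|x\|\le1\}$. These distances determine $\caM(I)$. They are monotone in both endpoints of $I$, so they are all continuous at almost every $I$. At such an arc, Assumption \ref{ass:duality} gives $\widehat\caR(\Lambda_I)=\caM(I)$. A sequence of independent uniformly distributed directions thus almost surely has the required properties.
\end{proof}

All arcs below have endpoints in this set. Note that $\caM(I\cup J)=\caM(I)\vee\caM(J)$ for adjacent arcs. If $\bar I$ lies in the interior of $J$, there is a type I factor between $\caM(I)$ and $\caM(J)$. Indeed, the isomorphism $\caM(I)\vee\caM(J')\simeq\caM(I)\vN\caM(J')$ of Lemma \ref{lem:split} is spatial, since both algebras have infinite commutants.

\begin{lemma}
A non-zero representation on a separable space is a sector if and only if its restriction to each $\caA_I$ extends normally to $\caM(I)$. For every $I$, each sector is equivalent to a representation $\rho$ on $\caH$ with $\rho(a)=a$ for $a\in\caA_{I'}$.
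\end{lemma}

\begin{proof}
Each $\Lambda_I$ lies in the complement of a cone, so sectors have normal extensions. Conversely, every cone and every cone complement lies in some $\Lambda_I$ up to finitely many sites, and these do not affect normality. So we obtain a normal representation of the factor $\caR(\Lambda^c)$, whose commutant contains a copy of the infinite factor $\caR(\Lambda)$. Any two such representations on separable spaces are unitarily equivalent.
\end{proof}

We say that such a $\rho$ is \emph{localized} in $I$. We recall the usual braided structure \cite{Naaijkens,Ogata}. By duality, a sector localized in $K$ defines a normal endomorphism of $\caM(K)$. Intertwiners between two such sectors lie in $\caM(K)$, and they are exactly the intertwiners of the endomorphisms. Thus $\Delta$ is equivalent to a full tensor subcategory of $\End(\caM(K))$, with composition as the product. The braiding $\epsilon(\rho,\sigma)\in(\rho\sigma,\sigma\rho)$ is the natural family that equals $1$ whenever the localization arc of $\rho$ precedes that of $\sigma$ in $K$.

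\subsection{Modular tensor category}

\subsubsection{The canonical representation}\label{sec:canonical}
A \emph{pair} $P=(I,J)$ consists of two arcs with disjoint closures. Put
\[
\caN_P=\caR(\Lambda_I\cup\Lambda_J)\simeq\caM(I)\vN\caM(J),\qquad\widehat\caN_P=\widehat\caR(\Lambda_I\cup\Lambda_J),
\]
and let $E_P$ be the expectation of Proposition \ref{prop:index}. The complementary pair $P'$ satisfies $\widehat\caN_P'=\caN_{P'}$. As for any finite-index inclusion of infinite factors \cite{Longo,LR}, there is $v\in\widehat\caN_P$ with
\begin{equation}\label{eq:basis}
E_P(vv^*)=1,\qquad x=E_P(xv^*)v\quad\text{for all }x\in\widehat\caN_P .
\end{equation}
It is unique up to left multiplication by a unitary of $\caN_P$. The dual canonical endomorphism $\theta(n)=E_P(vnv^*)$ of $\caN_P$ satisfies $vn=\theta(n)v$, and its dimension is $d(\theta)=[\widehat\caN_P:\caN_P]$.

Let $\Theta$ be the representation of $\caA\otimes\caA$ on $\caH\otimes\caH$ that is given by $\theta$ on $\caA_I\otimes\caA_J$ and by the identity on $\caA_{I'}\otimes\caA_{J'}$. Its commutant is $\theta(\caN_P)'\cap\caN_P$, which is finite dimensional. Write $\Theta_1,\Theta_2$ for its restrictions to the two tensor factors.

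\begin{lemma}\label{lem:Theta}
Up to unitary equivalence, $\Theta$ is independent of $P$ and $v$. Both $\Theta_1$ and $\Theta_2$ are sectors.
\end{lemma}

\begin{proof}
Changing $v$ conjugates $\Theta$ by a unitary of $\caN_P$. Any two pairs are joined by a chain of inclusions, so let $P\subset\tilde P$. Let $\mathcal G$ be the algebra of observables in the cones of $\tilde P$ but not in those of $P$. Duality in each tensor factor gives $\caN_{\tilde P}\cap\mathcal G'=\caN_P$. Since $E_{\tilde P}(\widehat\caN_P)$ commutes with $\mathcal G$, the map $E_{\tilde P}$ restricts to an expectation onto $\caN_P$, which must be $E_P$.

The same identity for $\tilde P'\subset P'$ reads $\caN_{P'}\cap\mathcal G'=\caN_{\tilde P'}$. Taking commutants gives $\widehat\caN_{\tilde P}=\widehat\caN_P\vee\mathcal G$. The expansion \eqref{eq:basis}, with $E_{\tilde P}$ in place of $E_P$, holds on $\mathcal G\widehat\caN_P$, and hence on $\widehat\caN_{\tilde P}$ by normality. So the same $v$ serves for $\tilde P$. It commutes with $\mathcal G$, so it defines the same $\Theta$.

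Given an arc $L$, choose a pair with $I=L'$. Then $\Theta_1(a)=a\otimes1$ on $\caA_L$, which is normal. The same argument applies to $\Theta_2$.
\end{proof}

\subsubsection{Finiteness}

\begin{proposition}\label{prop:finite}
There are finitely many classes of irreducible sectors, and each is contained in $\Theta_2$. Every sector is a direct sum of irreducible sectors.
\end{proposition}

\begin{proof}
Let $\rho$ and $\rho'$ be equivalent sectors localized in $I$ and $J$, and let $u\in(\rho,\rho')$ be unitary. Then $u\in\widehat\caN_P$, so $u=nv$ with $0\ne n\in\caN_P$. For $b\in\caA_J$, the relation $ub=\rho'(b)u$ gives $n\theta(b)=\rho'(b)n$. Viewed on $\caH\otimes\caH$, the operator $n$ also commutes with $1\otimes\caA_{J'}$. It is therefore a non-zero intertwiner from $\Theta_2$ to $1\otimes\rho'$. Thus every irreducible sector is contained in $\Theta_2$. Inequivalent ones give orthogonal central projections of $\Theta_2(\caA)''$. These lie in the commutant of $\Theta$, so there are finitely many.

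For the last claim we argue as in \cite{KLM}. Decompose a sector as a direct integral $\pi=\int^\oplus\pi_t$ of irreducible representations. For each of the countably many arcs $L$, choose a type I factor $\caM(L)\subset F_L\subset\caM(\tilde L)$, with $\tilde L$ a larger arc. Let $\caK_L$ be its ideal of compact operators. The normal extension of $\pi$ represents $\caK_L$ non-degenerately inside $\pi(\caA)''$. Hence the decomposition extends to $C^*(\caA_L,\caK_L)$, and $\caK_L$ acts non-degenerately in almost every fibre. A representation of this algebra that is non-degenerate on $\caK_L$ extends normally to $F_L$. So almost every $\pi_t$ is a sector. Only finitely many classes occur, and therefore $\pi$ is a direct sum of multiples of them \cite[\S8]{Dixmier}.
\end{proof}

\subsubsection{Conjugates}
By Proposition \ref{prop:finite}, $\Theta_1$ and $\Theta_2$ are sums of irreducible sectors. So $\Theta\simeq\bigoplus_{i=1}^m\rho_i\otimes\sigma_i$, with irreducible sectors $\rho_i$ localized in $I$ and $\sigma_i$ localized in $J$. Every irreducible class occurs among the $\sigma_i$. By duality, the isometries $w_i$ of this decomposition lie in $\caN_P$. Put $v_i=w_i^*v$. Then, on $\caM(K)$ for any $K\supset I\cup J$,
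\begin{equation}\label{eq:vi}
v=\sum_iw_iv_i,\qquad E_P(v_iv_j^*)=\delta_{ij},\qquad v_i\in(\id,\rho_i\sigma_i).
\end{equation}

\begin{proposition}\label{prop:rigid}
$\Delta_f$ is a unitary braided fusion category of global dimension $[\widehat\caN_P:\caN_P]$.
\end{proposition}

\begin{proof}
Each $\rho_i\otimes\sigma_i$ is a summand of $\theta$, so both factors have finite index. By Lemma \ref{lem:Theta}, any arc can play the role of $J$. Hence every irreducible sector localized in $K$ has finite index on $\caM(K)$, and $\Delta_f$ is closed under products. By \eqref{eq:vi} and Frobenius reciprocity, $\rho_i$ is conjugate to $\sigma_i$. The spaces $(\id,\bar\sigma\sigma)$ are one dimensional and the $v_i$ are linearly independent, so no class occurs twice among the $\sigma_i$. Therefore $d(\theta)=\sum_id(\sigma_i)^2$.
\end{proof}

\subsubsection{Non-degeneracy of the braiding}
The following proposition completes the proof of Theorem \ref{thm:modular}.

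\begin{proposition}
If an irreducible sector $\tau$ satisfies $\epsilon(\tau,\rho)\epsilon(\rho,\tau)=1$ for all $\rho\in\Delta_f$, then $\tau\simeq\id$.
\end{proposition}

\begin{proof}
Divide the circle into consecutive arcs $I_1,\dots,I_4$, and take $P=(I_1,I_3)$. Let $K$ consist of $I_1,I_2,I_3$ and an initial part of $I_4$. Localize $\tau$ in $I_2$, localize an equivalent sector $\tau'$ in $K\cap I_4$, and let $u\in(\tau,\tau')$ be unitary. Then $u$ commutes with $\caN_P$.

By the order of the arcs, $\epsilon(\tau,\sigma_i)=1$ and $\epsilon(\rho_i,\tau)=1$. The hypothesis gives $\epsilon(\tau,\rho_i)=1$, so $\epsilon(\tau,\rho_i\sigma_i)=1$. Naturality applied to $v_i$ now gives $\tau(v_i)=v_i$. Also $\tau'(v_i)=v_i$, because $v_i\in\caM(I_4')$. Hence $u$ commutes with every $v_i$.

By \eqref{eq:basis} and \eqref{eq:vi}, it follows that $u\in\widehat\caN_P'\simeq\caM(I_2)\vN\caM(I_4)$. We have $u\tau(a)=au$ for $a\in\caM(I_2)$. Applying a suitable normal functional to the second tensor factor produces a non-zero element of $(\tau,\id)$.
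\end{proof}

\section{Gapped ground states}\label{sec:gapped}

\subsection{Entropy bounds}
We call $\omega$ a \emph{gapped ground state} if, for some uniformly bounded finite-range interaction, its GNS Hamiltonian satisfies $H\Omega=0$ and $H\ge g(1-|\Omega\rangle\langle\Omega|)$ with $g>0$. Such a state is pure. The vector $\Omega$ has finite Schmidt rank across the boundary of any finite set, so the entropies $S(X)$ of finite and cofinite sets are defined. In particular, the mutual information across a collar is the local quantity
\begin{equation}\label{eq:collar}
\MI\bigl(Q:(Q^{+w})^c\bigr)=S(Q)+S(Q^{+w})-S(Q^{+w}\setminus Q).
\end{equation}

\begin{assumption}\label{ass:entropy}
There are $C>0$ and $0<\eta<1$ such that, for all $\ell\ge1$ and all squares $Q$ of side at most $\ell$,
\[
S(Q)\le C\ell,\qquad\MI\bigl(Q:(Q^{+w})^c\bigr)\le w,\quad\text{where }w=\lceil C\ell^{1-\eta}\rceil .
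\]
\end{assumption}

The mutual information is allowed to grow almost as fast as the perimeter. The following theorem is proven in Appendix \ref{app:cluster}.

\begin{theorem}\label{thm:gapped}
A gapped ground state that satisfies Assumption \ref{ass:entropy} satisfies Assumption \ref{ass:cluster}. If it is also periodic, then it satisfies approximate Haag duality and $\Delta_f$ is a unitary modular tensor category.
\end{theorem}

\subsection{Verification for thermodynamic limits}
Consider a Hamiltonian on a finite box, with a unique ground state and gap at least $g$. We quote two estimates from the preprint \cite{OAI}. Their constants depend only on $g$, the local dimension, and the range and strength of the interaction.
\begin{itemize}
\item[(a)] The area law $S(X)\le C|\partial X|$, where $\partial X$ is the edge boundary (Theorem 1.1 there).
\item[(b)] The collar estimate (step 3 of Section 1.4 there, with $A$ the whole domain and a square target). For some $\eta>0$, a square of side $\ell$ has mutual information at most $C\ell^{1-\eta}$ with the sites at distance more than $C\ell^{1-\eta}$ from it.
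\end{itemize}

\begin{corollary}\label{cor:limits}
Let $H_n$ be Hamiltonians of uniformly bounded range and strength on boxes increasing to $\Z^2$, which agree with a fixed interaction away from the boundary. Suppose they have unique ground states and gaps at least $g>0$. Then every periodic weak-$*$ limit point $\omega$ of these ground states satisfies approximate Haag duality. Its sectors are direct sums of irreducible ones, and $\Delta_f$ is a unitary modular tensor category.
\end{corollary}

\begin{proof}
For local $a$, the inequality $\omega(a^*[H,a])\ge g(\omega(a^*a)-|\omega(a)|^2)$ passes to the limit. So $\omega$ is a gapped ground state. By \eqref{eq:collar}, the estimates (a) and (b) pass to the limit too, and they give Assumption \ref{ass:entropy}. Now apply Theorems \ref{thm:gapped} and \ref{thm:modular}.
\end{proof}

One may also let $H_n$ act on two layers that are coupled only near the boundary, that is, on a sphere. The limit state on one layer is pure by the same inequality, so the layers decouple in the limit. Both quantities in Assumption \ref{ass:entropy} are non-negative and additive over the layers, so the proof goes through. Thus no gapped boundary is required.

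\section{Commuting projector models}\label{sec:commuting}

\subsection{Local topological order}
Consider a locally finite family of commuting projections in $\caA$, called \emph{terms}, whose supports have diameter at most $r_0$. Let $\Pi_X$ be the product of the terms supported in $X$. Let $\omega$ be a state with $\omega(p)=1$ for every term $p$. We impose the usual condition of local topological order \cite{BHM,JNPW}.

\begin{assumption}\label{ass:LTO}
There is $\ell\ge r_0$ such that $\Pi_{Q^{+\ell}}\,a\,\Pi_{Q^{+\ell}}=\omega(a)\Pi_{Q^{+\ell}}$ for all squares $Q$ and all $a\in\caA_Q$.
\end{assumption}

Then $\omega$ is the only state that takes the value $1$ on all terms. So it is pure, and the product of all terms is $|\Omega\rangle\langle\Omega|$.

\begin{theorem}\label{thm:center}
Suppose Assumption \ref{ass:LTO} holds, and that $\omega$ is periodic or satisfies Assumption \ref{ass:duality}. Then there is a unitary fusion category $\caC$ and a unitary braided equivalence $\Delta_f\simeq Z(\caC)$.
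\end{theorem}

Levin--Wen models satisfy Assumption \ref{ass:LTO} \cite{JNPW} and realize every $Z(\caC)$ \cite{BK2}. Hence the anyon theories of periodic models in this class are exactly the centers of unitary fusion categories. In particular, a single semion and the three-fermion theory do not occur.

\subsection{Verification of assumptions}
Divide the terms into two families, with products $\Pi_1$ and $\Pi_2$. If $a$ commutes with the first family and $b$ with the second, then
\begin{equation}\label{eq:factor}
\omega(ab)=\langle\Omega,a\Pi_1\Pi_2b\,\Omega\rangle=\omega(a)\omega(b).
\end{equation}
So $D(X,Y)=0$ whenever no term meets both $X$ and $Y$. Assumption \ref{ass:cluster} follows, and Theorem \ref{thm:modular} applies. We need one further property, which is proven in Appendix \ref{app:hole}.

\begin{lemma}\label{lem:hole}
For finite $F\subset\Gamma$, the space $\caH^F$ of vectors in $\caH$ fixed by all terms not supported in $F$ is finite dimensional.
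\end{lemma}

\subsection{Cutting a cone}
Let $K=I_-\cup I_0\cup I_+$ be a small arc made of three consecutive arcs, with the direction $(1,0)$ in the interior of $I_0$. Put $\caM=\caM(K)$. We cut $\caM$ along this direction by distributing the terms between the two sides, in the spirit of \cite{BV}.

\begin{proposition}\label{prop:cut}
There are commuting factors $C_\pm=\caM(I_\pm)\vee C_\pm^0$, with $C_\pm^0\subset\caM(I_0)$, such that $C:=C_+\vee C_-\simeq C_+\vN C_-$ and $C'\cap\caM=\C$.
\end{proposition}

\begin{proof}
Let $\Gamma_+=\{x_2>r_0\}$ and $\Gamma_-=\{x_2\le0\}$. No term meets both sets. Among the terms supported in $\Lambda_{I_0}$, let $\mathcal S_+$ consist of those that meet $\Gamma_+$, and let $\mathcal S_-$ consist of the others. Define
\[
\caB_\pm^0=\bigl(\caA_{\Lambda_{I_0}\cap\Gamma_\pm}\cup\mathcal S_\pm\bigr)'',\qquad\caB_\pm=\caM(I_\pm)\vee\caB_\pm^0,\qquad\caQ=(\caB_+\vee\caB_-)'\cap\caM .
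\]
The algebras $\caB_+$ and $\caB_-$ commute, and $\caQ\subset\caM(I_0)$ by duality.

The algebra $\caQ$ commutes with all terms supported in $\Lambda_{I_0}$. It also commutes with all observables outside the half-strip $\Lambda_{I_0}\setminus(\Gamma_+\cup\Gamma_-)$. So it commutes with all but finitely many terms, and it preserves some $\caH^F$. By Lemma \ref{lem:hole}, $\caQ$ has a finite-dimensional direct summand whose unit fixes $\Omega$. Choose a minimal projection $e\in\caQ$ with $e\Omega\ne0$. The centers of $\caB_\pm$ and of $\caB_+\vee\caB_-$ lie in the center of $\caQ$. Hence $\caB_\pm e$ are factors, and together they generate an irreducible subfactor of $e\caM e$.

Next we show that they generate a tensor product. Split off from $\caB_\pm$ the matrix algebra of the finitely many sites of $\Lambda_{I_\pm}\setminus\Gamma_\pm$. The remaining part of $\caB_+$ commutes with every term that does not meet $\Gamma_+$. The remaining part of $\caB_-$ commutes with every term that does. By \eqref{eq:factor}, $\omega$ is a product state on these two parts. Multiplication therefore extends to a normal representation of $\caB_+\vN\caB_-$ on $z\caH$, where $z$ is the smallest central projection of $\caB_+\vee\caB_-$ that fixes $\Omega$. Since $e$ is minimal and $e\Omega\ne0$, we have $e\le z$. Thus $\caB_+e\vee\caB_-e\simeq\caB_+e\vN\caB_-e$.

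Finally, $e$ commutes with the infinite factor $\caR(\Lambda_{I_0}\cap\Gamma_+)$, so it is an infinite projection of $\caM(I_0)$. Choose an isometry $w\in\caM(I_0)$ with $ww^*=e$. Then $C_\pm=w^*\caB_\pm w$ and $C_\pm^0=w^*\caB_\pm^0w$ have the required properties.
\end{proof}

Let $\iota:C\to\caM$ be the inclusion. We use the following result of Izumi, Longo and Popa \cite[Section 3]{ILP}, in the same way as \cite[Proposition 2.3]{KL}. Let $N\subset L$ be an irreducible inclusion of infinite factors with separable preduals and a faithful normal conditional expectation. Then each irreducible $N$--$N$ bimodule of finite index has finite multiplicity in $L^2(L)$.

\begin{lemma}\label{lem:gamma}
The inclusion $C\subset\caM$ has finite index, and $\iota\bar\iota$ is equivalent to an object of $\Delta_f$.
\end{lemma}

\begin{proof}
Put $N=\caM(K')=\caM'$ and $P=(I_0,K')$. Then $N\subset C'\subset\widehat\caN_P$, and $N\subset C'$ is irreducible. For a faithful normal state $\varphi$ on $\caM(I_0)$, the map $(\varphi\otimes\id)\circ E_P$ is a faithful normal expectation of $\widehat\caN_P$ onto $N$. It restricts to one on $C'$. The GNS construction for these expectations embeds $L^2(C')$ in $L^2(\widehat\caN_P)$ as an $N$--$N$ bimodule. Since $\theta\simeq\bigoplus_i\rho_i\otimes\sigma_i$, the latter is a sum of copies of the bimodules of the finitely many $\sigma_i$. By the quoted result, $L^2(C')$ is a finite sum of them. So $N\subset C'$ has finite index, and therefore so does $C\subset\caM$.

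Both $\caM$ and $\caM'$ are infinite, so $\caM$ acts standardly on $\caH$. Let $j=J(\cdot)J$, where $J$ is a modular conjugation. Then $j(C')$ is the basic construction for $C\subset\caM$. Hence $j$ carries $L^2(C')$ to the $\caM$--$\caM$ bimodule of $\iota\bar\iota$.

Let $\sigma'$ and $\sigma$ be equivalent sectors localized in $K'$ and $K$. A unitary equivalence between them intertwines the actions $m\sigma'(m')$ and $\sigma(m)m'$ of $m\in\caM$, $m'\in N$. This says that $j\sigma'j$ is conjugate to $\sigma$. So every summand of $\iota\bar\iota$ is conjugate to an irreducible sector, and the claim follows from Proposition \ref{prop:rigid}.
\end{proof}

\subsection{Equivalence to $Z(\caC)$}
The remaining step is a dimension count modelled on chiral $\alpha$-induction \cite{BEK}. We use three standard facts. Morita equivalent fusion categories have the same global dimension, and $\dim Z(\caC)=(\dim\caC)^2$ \cite{Mueger}. A braided tensor functor from a non-degenerate braided fusion category to a braided fusion category is fully faithful \cite[Corollary 3.26]{DMNO}.

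\begin{proof}[Proof of Theorem \ref{thm:center}]
Write $I_\pm=J_\pm\cup\tilde J_\pm$, with $J_\pm$ adjacent to $I_0$. A sector $\rho\in\Delta_f$ localized in $J_+$ preserves $\caM(I_+)$, and it acts trivially on $\caM(I_0)$ and on $C_-$. So it restricts to an endomorphism $\rho_+$ of $C_+$, and
\begin{equation}\label{eq:restrict}
\rho\iota=\iota(\rho_+\otimes\id).
\end{equation}
Intertwiners between such sectors lie in $\caM(J_+)\subset C_+$. Hence $\rho\mapsto\rho_+$ is a unitary tensor functor from $\Delta_f$ to $\End(C_+)$. The summands of the $\rho_+$ generate a unitary fusion category $\caC_+$, taken full in $\End(C_+)$. Define $\caC_-$ in the same way from $J_-$.

\emph{Upper bound.} By Lemma \ref{lem:gamma}, the summands of the $\bar\iota\rho\iota$, for $\rho\in\Delta_f$, form a fusion category that is Morita equivalent to $\Delta_f$. By \eqref{eq:restrict} it contains each $\rho_+\otimes\id$, and likewise each $\id\otimes\rho_-$. It therefore contains $\alpha\otimes\beta$ for all irreducible $\alpha\in\caC_+$ and $\beta\in\caC_-$. These products are irreducible and pairwise inequivalent, so
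\begin{equation}\label{eq:upper}
\dim\caC_+\cdot\dim\caC_-\le\dim\Delta_f .
\end{equation}

\emph{Lower bound.} Let $\rho,\sigma$ be localized in $J_+$. Choose a unitary $u\in(\rho,\tilde\rho)$ with $\tilde\rho$ localized in $\tilde J_+$. Then $u\in\caM(I_+)\subset C_+$. Set
\[
c_\rho(\sigma)=\sigma(u^*)u=\epsilon(\sigma,\rho)^*.
\]
We claim that $c_\rho$ is natural for all morphisms of $\caC_+$. Any $t\in(\sigma_+,\sigma'_+)$ commutes with $\caM(\tilde J_+)$. By duality it lies in $\caM(K\setminus\tilde J_+)$, so $\tilde\rho(t)=t$. Consequently
\[
c_\rho(\sigma')\rho(t)=\sigma'(u^*)\tilde\rho(t)u=\sigma'(u^*)\,t\,u=t\,c_\rho(\sigma).
\]
Thus $c_\rho$ extends to summands. By the braid equations it is a unitary half-braiding for $\rho_+$, and $\rho\mapsto(\rho_+,c_\rho)$ is a unitary braided functor $\Delta_f^{\rm rev}\to Z(\caC_+)$. The mirror argument gives a unitary braided functor $\Delta_f\to Z(\caC_-)$.

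Both functors are fully faithful, because $\Delta_f$ is modular. Hence $\dim\Delta_f\le(\dim\caC_\pm)^2$. Together with \eqref{eq:upper}, this forces equality in both cases. A full fusion subcategory of full dimension is the whole category, so $\Delta_f\simeq Z(\caC_-)$.
\end{proof}

\appendix

\section{Clustering of gapped ground states}\label{app:cluster}

We prove Theorem \ref{thm:gapped} by descending through length scales. At each scale we enlarge a region at a small cost in information, and then use the gap to restore a small error. Entropy chain rules over two families of regions, and amplification by the gap, are also used in \cite{OAI}. The bounds \eqref{eq:chain} and an exchange of two copies appear in \cite{Storage}. The Gaussian filter is that of \cite{HK}. In this appendix distances are taken in the sup norm, and $\Fid(\varrho,\varsigma)=\|\sqrt\varrho\sqrt\varsigma\|_1$.

\subsection{Enlarging a region}
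If $T,W,Y,V$ partition a system in a pure state, then
\begin{equation}\label{eq:chain}
\MI(T:Y|W)=\MI(T:Y|V)\le\min\{\MI(T:WY),\ \MI(T:VY),\ 2S(T)\}.
\end{equation}

\begin{lemma}\label{lem:enlarge}
Tile $\Gamma$ by square cells of large side $s$. Let $X_0\subset X_1$ be finite unions of cells that differ by $n$ cells. There is a set $X'$ with $X_1\subset X'\subset X_1^{+2s}$ such that
\[
\MI(X'\setminus X_0:Y|X_0)\le Cns^{1-\eta}
\]
for every cofinite $Y$ disjoint from $X_1^{+2s}$.
\end{lemma}

\begin{proof}
Let $w$ be given by Assumption \ref{ass:entropy} for $\ell=2s$. We may assume $s>4w$. Colour the cells as a checkerboard. Call a cell \emph{new} if it lies in $X_1\setminus X_0$, and \emph{active} if it is not in $X_0$ and lies in the $5\times5$ block around a new cell. Starting from $W=X_0$, we add sets $T$ to $W$ one at a time, and bound each $\MI(T:Y|W)$ by \eqref{eq:chain}.

First, for each active black cell, add the concentric square $T$ of side $s-2w$. Its $w$-neighbourhood avoids $W\cup Y$, so the cost is at most $w$.

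Second, complete the four $2w\times2w$ corners of each active cell by adding squares of side $w$. Each costs at most $2Cw$, by the area bound.

Third, for each white cell $Q$ in the $3\times3$ block around a new cell, add $T=Q^{+w}\setminus W$. The ring $Q^{+2w}\setminus Q^{+w}$ already lies in $W$, by the first two steps. So $V\cup Y$ avoids $Q^{+2w}$, and the cost is at most $w$.

The resulting set $X'$ contains all new cells. There were $O(n)$ additions, and the chain rule gives the claim.
\end{proof}

\subsection{Amplification}

\begin{lemma}\label{lem:amplify}
Let $X'$ be finite and $Y'$ cofinite, with $\dist(X',Y')>1$, and let $B$ be the set of remaining sites. Suppose $\omega_{X'\cup Y'}$ has fidelity at least $\delta$ with a normal product state. Then for $X\subset X'$ and $Y\subset Y'$,
\[
D(X,Y)\le C\delta^{-4}\Sigma^{c},\qquad\Sigma=\sum_{z\in B}e^{-\dist(z,X\cup Y)},
\]
where $C,c>0$ depend only on the interaction and the gap.
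\end{lemma}

\begin{proof}
We may assume $\Sigma<1$. By Uhlmann's theorem there is an isometry $w:\caH_B\to\caK_1\otimes\caK_2$ such that $w\Omega$ has overlap at least $\delta$ with a product vector for the partition $X'\caK_1\,|\,\caK_2Y'$. Its reduced state $\varrho$ on $X'\caK_1$ thus has an eigenvalue at least $\delta^2$.

Take two copies of the system, with ground vector $\Omega_2=\Omega\otimes\Omega$ and dynamics $\tau_t$. The gap is still $g$. Let $\mathsf F$ exchange the two copies of $X'$, and let $\mathsf F_1$ exchange the two copies of $\caK_1$. Then $b=(w\otimes w)^*\mathsf F_1(w\otimes w)$ is a contraction supported on $B$, and $G=b\mathsf F$ satisfies
\[
\langle\Omega_2,G\Omega_2\rangle=\operatorname{Tr}\varrho^2\ge\delta^4 .
\]

Let $O$ be a local contraction supported on $X\cup Y$ in the first copy, and put $O^\times=\mathsf FO\mathsf F$. The expectation of $O^\times$ is $(\omega_X\otimes\omega_Y)(O)$. We have
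\[
G\tau_t(O)-\tau_t(O^\times)G=b\bigl(\mathsf F\tau_t(O)\mathsf F-\tau_t(O^\times)\bigr)\mathsf F+[b,\tau_t(O^\times)]\mathsf F .
\]
The Lieb--Robinson bound \cite{NS} states that, for some $v\ge1$,
\[
\|[a,\tau_t(O^\times)]\|\le C\|a\|e^{v|t|}\sum_{z\in\operatorname{supp}a}e^{-\dist(z,X\cup Y)}.
\]
This bounds the second summand. For the first, note that conjugation by $\mathsf F$ changes only the interaction terms that cross the boundary of $X'$. These lie within a bounded distance of $B$. Duhamel's formula and the same bound therefore give
\begin{equation}\label{eq:twisted}
\|G\tau_t(O)-\tau_t(O^\times)G\|\le Ce^{2v|t|}\Sigma .
\end{equation}

Put $T=\log(1/\Sigma)/(4v)$. Take the expectation of $G\tau_t(O)-\tau_t(O^\times)G$ in $\Omega_2$, and average over $t$ with the centered Gaussian of variance $T/g$. By the gap, the result is
\[
\langle\Omega_2,G\Omega_2\rangle\,(\omega-\omega_X\otimes\omega_Y)(O)
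\]
up to an error $2e^{-gT/2}$. On the other hand, the times $|t|\le T$ contribute at most $C\Sigma^{1/2}$ by \eqref{eq:twisted}, and the others at most $4e^{-gT/2}$. Dividing by $\delta^4$ proves the claim.
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Theorem \ref{thm:gapped}]
Fix $N$ and $0<\kappa\le1/2$. Let $R$ be large depending on these, and let $Z$ have at most $N$ points. Put
\[
t(x)=R+\dist(x,Z),\qquad U_a(X)=\{y:|y-x|\le a\,t(x)\text{ for some }x\in X\}.
\]
Since $t$ is $1$-Lipschitz, $U_b(U_a(X))\subset U_c(X)$ with $1+c=(1+a)(1+b)$. For $r=2^kR$, $k\ge0$, define
\[
a_r=r^{-\eta/4},\qquad\varepsilon_r=\exp(-r^{1-\eta/3}),\qquad\kappa_R=\kappa,\qquad1+\kappa_{2r}=\frac{1+\kappa_r}{(1+a_r)(1+10a_r)} .
\]
For large $R$, all $\kappa_r$ are positive. We claim that
\begin{equation}\label{eq:claim}
D\bigl(X,U_{\kappa_r}(X)^c\bigr)\le\varepsilon_r\qquad\text{for every finite }X\subset\{t\ge r\}.
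\end{equation}
The case $r=R$ gives Assumption \ref{ass:cluster}, because $D$ is the supremum of its values on finite subsets. The rest of the theorem then follows from Theorem \ref{thm:modular}.

Let $X\subset\{t\ge r\}$ be finite. Put $a=a_r$ and use cells of side $s=\lfloor ar\rfloor$. Let $X_1$ be the union of the cells that meet $U_a(X)$. Let $X_0$ be the union of those cells of $X_1$ that lie in $\{t\ge2r\}$. Since $t\ge r/2$ on $U_a(X)$, we have $X_1^{+(2s+1)}\subset U_{10a}(X)$. In particular, if $X_0$ is non-empty, then
\[
\frac{\max_{X_0}t}{2r}\le\frac34\cdot\frac{\max_Xt}{r}.
\]
The claim is trivial for the empty set. So, by induction on this ratio, we may assume \eqref{eq:claim} for $X_0$ at scale $2r$. With $Y'=U_{\kappa_{2r}}(U_{10a}(X))^c$, this gives $D(X_0,Y')\le\varepsilon_{2r}$.

The cells of $X_1\setminus X_0$ lie in $\{t\le3r\}$, so there are at most $CNa^{-2}$ of them. Lemma \ref{lem:enlarge} provides a set $X'$ with
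\[
\mathcal I:=\MI(X'\setminus X_0:Y'|X_0)\le CNa^{-2}s^{1-\eta}\le CNr^{1-\eta/2}.
\]
By the Fawzi--Renner theorem \cite{FR}, there is a channel $\mathcal E$ from $X_0$ to $X'$ with
\[
\Fid\bigl(\omega_{X'\cup Y'},(\mathcal E\otimes\id)\,\omega_{X_0\cup Y'}\bigr)\ge e^{-\mathcal I/2}.
\]
Changing one argument of $\Fid$ by $\varepsilon$ in trace norm changes its value by at most $\sqrt\varepsilon$. Hence the fidelity of $\omega_{X'\cup Y'}$ with the product state $\mathcal E(\omega_{X_0})\otimes\omega_{Y'}$ is at least
\[
\delta=e^{-\mathcal I/2}-\sqrt{\varepsilon_{2r}}\ge\tfrac12\exp(-CNr^{1-\eta/2}).
\]

Now apply Lemma \ref{lem:amplify} with $Y=U_{\kappa_r}(X)^c$. A site $z\in B$ lies outside $U_a(X)$, so $\dist(z,X)\ge a\,t(z)/2$. Also $U_a(B)\subset U_{\kappa_r}(X)$, so $\dist(z,Y)\ge a\,t(z)$ and $t(z)\ge r/2$. There are at most $N(2u+1)^2$ sites with $t\le u$. Therefore $\Sigma\le e^{-ar/5}$, and
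\[
D(X,Y)\le C\exp\bigl(CNr^{1-\eta/2}-cr^{1-\eta/4}\bigr)\le\varepsilon_r .
\]
Every largeness condition on $R$ used here is independent of $X$, $Z$ and $k$. This proves \eqref{eq:claim}.
\end{proof}

\section{Ground states with a hole}\label{app:hole}

The following argument adapts the bound of Bravyi, Poulin and Terhal \cite{BPT}.

\begin{proof}[Proof of Lemma \ref{lem:hole}]
Choose an integer $L>2\ell$ with $F\subset[-L/2,L/2]^2$. Call a square \emph{good} if it lies in one of the half-planes $\{\pm x_i\ge L\}$. Let $\psi_1,\dots,\psi_m\in\caH^F$ be orthonormal. All entropies below refer to the vector $m^{-1/2}\sum_i\psi_i\otimes e_i$, with reference system $\mathsf R=\C^m$. By Assumption \ref{ass:LTO}, a good square $Q$ has zero mutual information with $(Q^{+\ell})^c\cup\mathsf R$.

For large $n$, partition the box $B_n=[-n,n]^2$ as follows. Take the four good squares given by $L\le|x_1|,|x_2|\le n-L$. Let $V$ consist of the other sites for which neither $|x_1|$ nor $|x_2|$ lies in $[2L,n-2L]$. Its size does not depend on $n$. What remains is a union $T$ of twelve rectangles $T_k$, at mutual distance greater than $L$. Each of them lies in a good square.

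Let $a_k\in\caA_{T_k}$, and let $p_k$ be the product of the terms that meet $T_k$. Then $p_ka_kp_k$ commutes with every term. By Assumption \ref{ass:LTO}, it acts on $\caH^F$ as the scalar $\omega(a_k)$. Since $p_k$ commutes with $a_j$ for $j\ne k$,
\[
\Bigl\langle\psi_i,\prod_ka_k\,\psi_j\Bigr\rangle=\Bigl\langle\psi_i,\prod_kp_ka_kp_k\,\psi_j\Bigr\rangle=\delta_{ij}\prod_k\omega(a_k).
\]
Thus $\MI(T:\mathsf R)=0$, and so $\MI(T\cup V:\mathsf R)\le2|V|\log d$.

Now add the four squares one at a time. The $\ell$-collar of each lies in $T\cup V$, so by \eqref{eq:chain} these additions cost nothing. Hence $\MI(B_n:\mathsf R)\le2|V|\log d$. As $n\to\infty$, the left-hand side increases to $2\log m$. Therefore $m\le d^{|V|}$.
\end{proof}

\end{document}
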